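\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools,hyperref}
\theoremstyle{definition}
\newtheorem{dummy}{}[section]
\newtheorem{theorem}[dummy]{Theorem}
\newtheorem{lemma}[dummy]{Lemma}
\newtheorem{example}[dummy]{Example}
\newtheorem{corollary}[dummy]{Corollary}
\newtheorem{definition}[dummy]{Definition}
\newtheorem{proposition}[dummy]{Proposition}
\newtheorem*{FalseHope}{False Hope}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\Cat}{\mathbf{Cat}}
\newcommand{\mass}{\mathbf{mass}}
\newcommand{\RR}{\mathbf{RR}}
\newcommand{\CP}{\mathbf{CP}}
\newcommand{\wt}{\mathbf{wt}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
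\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}

\begin{document}
\title[Simultaneous cores and plane curve singularities]{From simultaneous cores to a Rogers--Ramanujan product for every plane curve singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The mass of a local ring with finite residue field is the sum of $1/|\Aut M|$ over its finite modules. For the curve $y^a=x^b$ it is the infinite rank version of a generating function for simultaneous $(a,b)$-cores, and Huang, Jiang and Oblomkov predicted that it is a product of Rogers--Ramanujan type.

We determine the mass of every one dimensional Cohen--Macaulay local ring with finite residue field. It is infinite unless the ring is planar. For every planar ring, reduced or not, in equal or mixed characteristic, it is an explicit modular product read off from a resolution. We also prove that the Cohen--Lenstra series of a reduced such ring, divided by that of its normalization, is entire if and only if the ring is planar.
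\end{abstract}
\maketitle

\section{Introduction}
This paper shows that products of Rogers--Ramanujan type, which have recently appeared as infinite rank limits of rational Catalan numbers, are attached to all plane curve singularities.

Simultaneous cores describe the modules over one family of singularities, $y^a=x^b$. A recurring question in rational Catalan combinatorics is how much survives for an arbitrary plane curve, where there is no torus action and no known cell decomposition. We find that in infinite rank the general answer is built entirely out of the answers for $y^a=x^b$.

\subsection{Background: cores, modules and mass}
Local rings are complete and Noetherian, with maximal ideal $\m$ and finite residue field $k$. Throughout,
$$q=1/|k|,\qquad (z;q)_r=\prod_{i=0}^{r-1}(1-zq^i),\qquad (q)_r=(q;q)_r.$$
The letter $A$ denotes a regular local ring of dimension two, such as $k[[x,y]]$ or $\Z_p[[y]]$. A ring is \emph{planar} if it has the form $A/(f)$ with $0\neq f\in\m$. It is a \emph{branch} if $f$ is irreducible.

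\subsubsection{Cores as modules}
Let $a$ and $b$ be relatively prime. The $(a,b)$-cores correspond to the subsets of $\N$ that contain $0$ and are closed under adding $a$ and $b$ \cite{Anderson}. Johnson \cite{Johnson} identified them with the lattice points of a simplex, and used this to study their generating function $\Cat_{a,b}(q,t)$ by length and co-skew length. The same subsets index the cells in the space of rank one torsion free modules over
$$R_{a,b}=k[[x,y]]/(y^a-x^b);$$
see \cite{GM}. Such modules can be counted in every rank, and over any curve.

\begin{definition}
For a local ring $R$, let
$$\mu_r(R)=\sum_{N\subset R^r}|R^r/N|^{-r},\qquad Z_R(t)=\sum_M\frac{t^{\ell(M)}}{|\Aut M|},\qquad \mass(R)=Z_R(1).$$
Here $N$ runs over submodules of finite index, $M$ runs over isomorphism classes of finite modules, and $\ell$ is length. We call $Z_R(t)$ the \emph{Cohen--Lenstra series} of $R$.
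\end{definition}

For reduced planar $R$, the number $\mu_r(R)$ is a normalized count of torsion free modules of rank $r$ (Proposition \ref{prop:volume}). These numbers interpolate between cores and mass:
$$\mu_1(R_{a,b})=\frac{\Cat_{a,b}(q,1)}{1-q},\qquad \lim_{r\to\infty}\mu_r(R)=\mass(R).$$

\subsubsection{Earlier work}
A discrete valuation ring has mass $1/(q)_\infty$. This is Hall's formula \cite{Hall}, which underlies the Cohen--Lenstra heuristics \cite{CL}. Huang \cite{HuangNode} computed $Z_R(t)$ for the node, and Huang and Jiang \cite{HJ} computed it for $y^2=x^n$, where the Andrews--Gordon products appear. These examples led them to ask whether, for all plane curves, $Z_R(t)$ is an entire multiple of the series of the normalization, and whether its special values are modular.

Huang, Jiang and Oblomkov \cite{HJO} expressed $\mass(R_{a,b})$ as a sum over lattice points, the infinite rank rational Catalan series, and conjectured a product formula for it; see also \cite{HLOP}. We recall an announcement by Huang, Lau and Ono of a proof of that conjecture, in the finite form of our Theorem \ref{thm:torus}, using the rational shuffle theorem and a determinant for cylindric partitions. We have not been able to consult it. We claim no novelty for the case $R_{a,b}$, and the use of that determinant should be credited to them. We know of no earlier formula, proved or conjectured, for the mass of a branch with two or more Puiseux pairs.

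\subsection{The product formula}
\subsubsection{Resolving a branch}\label{sec:data}
Let $R=A/(f)$ be a branch, with normalization $S$ and valuation $\ord$. Choose generators $x,y$ of the maximal ideal of $A$, both nonzero in $R$. The \emph{slope} of $R$ is $\ord y/\ord x=b/a$, in lowest terms. Choose integers with $ai+bj=1$ and set
$$x'=x^iy^j,\qquad z=y^a/x^b,\qquad B=A[x',z^{\pm1}].$$
Euclid's algorithm on $(a,b)$ exhibits $B$ as a chart of an iterated blowup of $A$, and $B/x'B=k[z^{\pm1}]$. The image $R'$ of $B$ in $S$ is the \emph{strict transform}. It is a branch in the completion $A'$ of $B$ at a closed point of $x'=0$. Let $e$ be the degree of this point over $k$.

Repeat this with $A'$, keeping $x'$ as the first parameter, and stop when the first parameter is a uniformizer of the branch. The process ends: a singular branch is strictly smaller than its strict transform, and a regular branch needs at most one step. We obtain triples $(a_j,b_j,e_j)$ for $1\leq j\leq g$. Put $m_0=1$, $q_0=q$, and
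$$m_j=a_jm_{j-1}+b_j,\qquad q_j=q_{j-1}^{e_j},\qquad d_j=\prod_{i>j}a_ie_i.$$

\subsubsection{The products}
Writing $\|n\|$ for the distance from $n$ to $(a+b)\Z$, define
$$\RR_{a,b}(q)=\prod_{i\geq1,\ (a+b)\nmid i}(1-q^i)^{1-\min(a,\,b,\,\|ai\|)},\qquad \Theta_e(q)=\frac{(q)_\infty^e}{(q^e)_\infty}.$$
Thus $\RR_{2,3}$ is the first Rogers--Ramanujan product, the $\RR_{2,b}$ are Andrews--Gordon products, and $\RR_{1,b}=\Theta_1=1$.

\begin{theorem}\label{thm:main}
Let $R$ be a Cohen--Macaulay local ring of dimension one.
\begin{enumerate}
\item If $R$ is not planar, then $\mass(R)=\infty$.
\item If $R=A/(f_1\cdots f_s)$, with the $f_i$ irreducible but not necessarily distinct, then $\mass(R)=\prod_i\mass(A/(f_i))$.
\item If $R$ is a branch, then
$$\mass(R)=\frac1{(q_g)_\infty}\prod_{j=1}^g\left(\RR_{a_j,\,m_j-a_j}(q_{j-1})^{e_j}\,\frac{\Theta_{e_j}(q_{j-1}^{m_j})}{\Theta_{e_j}(q_{j-1})}\right)^{d_j}.$$
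\end{enumerate}
\end{theorem}

The exponents in $\RR_{a,b}$ are even and periodic in $i$. So for reduced planar $R$, the mass of $R$ divided by the mass of its normalization is a generalized eta quotient of weight zero: up to a power of $q$, it is a modular function.

\begin{example}\label{ex:cable}
Let $|k|$ be odd and let $R=k[[u^4,u^6+u^7]]$, the simplest branch with two Puiseux pairs. The triples are $(2,3,1)$ and $(2,1,1)$, so $m_1=5$ and $m_2=11$. Hence
$$(q)_\infty\,\mass(R)=\prod_{i\equiv\pm1\ (5)}\frac1{(1-q^i)^2}\prod_{i\not\equiv0,\pm5\ (11)}\frac1{1-q^i}.$$
\end{example}

\begin{example}
The theorem covers every proper quotient of $\Z_p[[y]]$ by a principal ideal, and so every completion of a monogenic order in a number field. The group ring $\Z_p[\Z/p^n]$ has $n+1$ regular branches, and so has mass $(1/p)_\infty^{-n-1}$.
\end{example}

\subsection{The \texorpdfstring{$t$}{t}-analog}
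The proof controls the error terms well enough to answer the analytic question too. If $R$ is reduced with normalization $S=\prod S_i$, and $S_i$ has residue degree $n_i$ over $k$, put
$$Z_S(t)=\prod_iZ_{S_i}(t^{n_i})=\prod_i\frac1{(t^{n_i}q^{n_i};q^{n_i})_\infty}.$$

\begin{theorem}\label{thm:entire}
Let $R$ be a reduced local ring of dimension one. Then $Z_R(t)/Z_S(t)$ is an entire function of $t$ if and only if $R$ is planar.
\end{theorem}

Together, the two theorems count the matrix solutions of an equation in two variables. For an affine curve $C$ over $k$, let $C(\Mat_n)$ be the set of algebra maps $k[C]\to\Mat_n(k)$.

\begin{corollary}\label{cor:matrices}
Let $C$ be a geometrically integral affine curve with planar singularities $R_P$, and let $\widetilde C$ be its normalization. As $n\to\infty$,
$$\frac{|C(\Mat_n)|}{|\widetilde C(\Mat_n)|}=\prod_P\frac{\mass(R_P)}{Z_{S_P}(1)}+O(q^n).$$
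\end{corollary}

For instance, let $|k|\equiv1\pmod4$. The curve $(y^2-x^3)^2=4x^5y+x^7$ is parametrized by $(u^4,u^6+u^7)$, and apart from the origin its only singularity is a split node. So the number of commuting pairs of $n\times n$ matrices satisfying this equation is asymptotic to $|k|^{n^2}$ times the product in Example \ref{ex:cable}.

\subsection{Initial motivation}
Recording the type of $N/xN$ turns the count of modules $N$ into a symmetric function. Each step of the resolution then acts on symmetric functions by a ring homomorphism. Composing these and evaluating, we attach to the $j$th exceptional curve a homomorphism $\rho_j$ from symmetric functions to $\C$. It is determined by its values on certain generators $\ee_1,\ee_2,\dots$.

\begin{FalseHope}
There is a constant $c$ with $\rho_j(\ee_r)=c\,q_j^{(m_j-1)r^2/2}$ for all $r$.
\end{FalseHope}

The symmetric function of a branch that meets the exceptional curve $d$ times is a sum of terms $\ee_{r+l_1}\cdots\ee_{r+l_d}$, indexed by the lattice of $d$-cores
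$$\Lambda_d=\Big\{l\in\Z^d\ \Big|\ \sum l_i=0\Big\}.$$
Under the False Hope, all earlier steps of the resolution would therefore enter only through $m_j$ and a factor $c^d$. We could replace them by any simpler sequence of blowups with the same $m_j$, and so reduce to a curve $y^a=x^b$. The hope does hold as $r\to\infty$, and the lattice sum decays quickly enough for this to suffice.

Recursions by ring homomorphisms go back to Waldspurger \cite{Waldspurger} and Kivinen and Tsai \cite{KT}, who treat tamely ramified regular elements; recent work on such module counts includes \cite{Cabling,Branches}. We need every rank and every characteristic, so Section \ref{sec:blowup} gives a direct proof, modeled on DeBacker's descent and recovery \cite{DeBacker}. The main new steps are the lattice sum of Section \ref{sec:sym} and the comparison of Section \ref{sec:branch}.

\section{Lattices and Volumes}\label{sec:volumes}
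This section rewrites $\mu_r$ as a count of torsion free modules, and proves the first two parts of Theorem \ref{thm:main}.

\subsection{Counting by generators}
Let $w_s$ be the sum of $1/|\Aut M|$ over the finite modules with exactly $s$ minimal generators. The number of $N\subset R^r$ with quotient $M$ is the number of surjections $R^r\to M$ divided by $|\Aut M|$. Hence
\begin{equation}\label{eq:ws}
\mu_r(R)=\sum_{s\leq r}w_s\frac{(q)_r}{(q)_{r-s}}.
\end{equation}
By monotone convergence, $\mu_r(R)$ increases to $\mass(R)$.

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
Let $d=\dim\m/\m^2$. If $d\leq2$, then by Cohen's structure theorem $R$ is a quotient of some $A$. The kernel is unmixed of height one, hence principal, and $R$ is planar. So $d\geq3$.

Now $(q)_sw_s$ is the sum of $|R^s/N|^{-s}$ over $N\subset\m R^s$. At least $|k|^{(d-1)s^2}$ of these $N$ contain $\m^2R^s$ and have colength $2s$. Thus $w_s\geq1$ for all $s$.
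\end{proof}

\subsection{Volumes}
Let $R=A/(g)$ be reduced, with normalization $S$ and total ring of fractions $K$. A \emph{lattice} in a finitely generated $K$-module $E$ is a compact open $R$-submodule. Normalize Haar measures so that $S^r\subset K^r$ and the maximal orders of $\End_K(E)$ have volume $1$. Give $\Aut_K(E)$ the Haar measure that agrees with the additive one on compact subgroups. This group has finitely many orbits on lattices, since $SN\supset N\supset\cc SN$ for the conductor $\cc$.

For an invariant function $F$ of lattices, or of chains of lattices, we write
$$\int_NF(N)=\sum_{\text{orbits}}\frac{F(N)}{\vol(\Aut N)}.$$
Along an equivariant map with finite fibers, such an integral can be computed by first summing over the fibers. For a lattice $N\subset K^r$ put
$$\wt(N)=\frac{|S/R|^{-r^2}}{\vol(\Aut N)}.$$
Since $R$ is Gorenstein, the dual $N^\vee=\Hom(N,R)\subset K^r$ satisfies
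\begin{equation}\label{eq:dual}
\vol(N)\vol(N^\vee)=\vol(R)^{2r}=|S/R|^{-2r}.
\end{equation}

\begin{proposition}\label{prop:volume}
We have $\mu_r(R)=\sum\wt(N)$, summed over isomorphism classes of lattices in $K^r$. More precisely, the measure giving weight $|R^r/N_1|^{-r}$ to each submodule $N_1\cong N$ of $R^r$ is $\wt(N)$ times the distribution of $hN$, for uniformly random $h\in\Hom(N,R^r)$. Furthermore, for all nonzero $f\in\m$,
$$\mu_r(A/(fg))=\mu_r(A/(f))\,\mu_r(A/(g)).$$
\end{proposition}

\begin{proof}
Let $L\subset A^r$ have finite quotient $M$, and put $\bar L=L/gL$. The kernel and cokernel of $\iota:\bar L\to R^r$ are those of $g$ on $M$, so they have the same size.

A lattice $N\subset K^r$ has a free resolution over $A$ by one square matrix. So $\Ext^2_A(N,-)=0$ and $|\Hom(N,M)|=|\Ext^1_A(N,M)|$. As $g$ kills $N$, we have $\Ext^1_A(N,L)=\Hom(N,\bar L)$, and likewise for $A^r$. This gives an exact sequence
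$$0\to\Hom(N,M)\to\Hom(N,\bar L)\to\Hom(N,R^r)\to\Ext^1_A(N,M)\to0.$$
Measure $\Hom(N,\bar L)$ so that the middle map locally preserves volume. Its total volume is then $\vol(N^\vee)^r$.

The finite index submodules of $\bar L$ isomorphic to $N$ are the $hN$ with $\det(\iota h)\neq0$. Each comes from a set $h\Aut N$ of volume $|\det\iota h|^r\vol(\Aut N)$, and has index $\vol(R)^r/(|\det\iota h|\vol N)$. The factors $|\det\iota h|$ cancel, and by \eqref{eq:dual}
$$\sum_{N_1\subset\bar L,\ N_1\cong N}|\bar L/N_1|^{-r}=\frac{\vol(N^\vee)^r\vol(N)^r}{\vol(R)^{r^2}\vol(\Aut N)}=\wt(N).$$
The case $L=A^r$ proves the first two statements.

Now sort the submodules $P\supset fgA^r$ of finite index in $A^r$ according to $L=\{v\mid gv\in P\}$, which contains $fA^r$. For fixed $L$, the map $P\mapsto P/gL$ is a bijection onto the finite index submodules of $\bar L$ that meet $\ker\iota$ trivially. These are the ones isomorphic to lattices. So each $L$ contributes $|A^r/L|^{-r}\mu_r(R)$.
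\end{proof}

Letting $r\to\infty$ proves Theorem \ref{thm:main}(2).

\subsection{Free summands}
By the Krull--Schmidt theorem, a lattice in $K^r$ is isomorphic to $R^{r-j}\oplus N_0$ for a unique class of lattices $N_0\subset K^j$ with no free summand.

\begin{lemma}\label{lem:free}
We have $\wt(R^{r-j}\oplus N_0)=\wt(N_0)/(q)_{r-j}$, and $\sum_{N_0}\wt(N_0)\leq\mass(R)$. If $x,y$ generate the maximal ideal of $A$ and $d=\ell(R/xR)$ is finite, then $y^{d-1}$ kills $N_0/xN_0$.
\end{lemma}

\begin{proof}
By \eqref{eq:dual}, adding $R^{r-j}$ multiplies the volume of the endomorphism ring by $|S/R|^{j^2-r^2}$. It adds a factor $\Mat_{r-j}(k)$ to the semisimple quotient, so it multiplies the proportion of units by $(q)_{r-j}$. This gives the first claim, and the second follows from $\mu_r\leq\mass$.

Write $N_0$ as the cokernel of a square matrix $U$ over $A$. Each row of $gU^{-1}$ defines a map $N_0\to R$, which cannot be onto. So $gU^{-1}$ has entries in $\m$. If $U$ has elementary divisors $y^{\nu_i}$ over $A/(x)$, then $gU^{-1}$ has elementary divisors $y^{d-\nu_i}$. Hence $\nu_i<d$.
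\end{proof}

\section{Symmetric Functions and the Lattice of Cores}\label{sec:sym}
We now refine the count of lattices to a symmetric function, and expand it over $\Lambda_d$.

\subsection{Counting flags}
Let $\Sym=\bigoplus\Sym_n$ be the ring of symmetric functions in $X_1,X_2,\dots$ over $\C$. For a finite module $V$ over a discrete valuation ring with residue field $k$, define $H_V\in\Sym$ by letting the coefficient of $X^\nu$ be the number of flags of submodules with successive lengths $\nu_1,\nu_2,\dots$. Let $\varepsilon$ be evaluation at $(1,0,0,\dots)$, so that $\varepsilon(H_V)=1$.

Let $Y$ be the alphabet with power sums $p_n(Y)=p_n(X)/(1-q^n)$, and put
$$\ee_r=q^{-\binom r2}e_r(Y),$$
with $\ee_r=0$ for $r<0$. The $\ee_r$ with $r\geq1$ freely generate $\Sym$. Let $P_\lambda$ be the Hall--Littlewood polynomial, $n(\lambda)=\sum\binom{\lambda_i'}2$, and $b_\lambda=\prod(q)_{\lambda'_i-\lambda'_{i+1}}$.

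\begin{lemma}\label{lem:HL}
If $V$ has type $\lambda$, then $H_V=q^{-n(\lambda)}b_\lambda P_\lambda(Y;q)$. In particular $H_{k^r}=(q)_r\ee_r$. The average of $H_V$ over all extensions $V\in\Ext^1(V_2,V_1)$ is $H_{V_1}H_{V_2}$.
\end{lemma}

\begin{proof}
The map $u_\lambda\mapsto q^{n(\lambda)}P_\lambda$ identifies the Hall algebra with $\Sym$, and sends $\sum_{|\lambda|=n}u_\lambda$ to $h_n$ \cite[III.3]{Macdonald}. So the flag counts are the coefficients of $h_\nu$ in the basis $q^{n(\lambda)}P_\lambda$, and the Cauchy identity gives the formula for $H_V$.

By Riedtmann's formula and $|\Hom|=|\Ext^1|$, the elements $|\Aut V|\,u_\lambda$ multiply by averaging over extensions. Since $|\Aut V|=q^{-|\lambda|-2n(\lambda)}b_\lambda$, the last claim follows.
\end{proof}

\subsection{The symmetric function of a curve}
Fix generators $x,y$ of the maximal ideal of $A$, with $x$ invertible in $K$. For a $K$-module $E$ define
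$$G(E)=\int_NH_{N/xN},\qquad G_r(R)=|S/R|^{-r^2}G(K^r).$$
Then $\varepsilon G_r(R)=\mu_r(R)$. If $R$ is regular with uniformizer $x$, then $G_r(R)=\ee_r$ and $\mu_r(R)=1/(q)_r$.

\begin{lemma}\label{lem:descent}
Let $E=\bigoplus K_i^{r_i}$, where the $K_i$ are the fraction fields of distinct branches $A/(f_i)$. Then $G(E)=q^{-I}\prod G(K_i^{r_i})$, where $I=\sum_{i<j}r_ir_j\,\ell(A/(f_i,f_j))$.
\end{lemma}

\begin{proof}
Split off one summand, $E=E_1\oplus E_2$ with $E_2=K_j^{r_j}$. Send a lattice $N$ to the pair $N_1=N\cap E_1$, $N_2=N/N_1$. The fiber of this map is $\Hom(N_2,E_1/N_1)=\Ext^1_A(N_2,N_1)$. A square presentation of $N_2$ has determinant $f_j^{r_j}$ up to a unit, so this group has length $r_j\,\ell(N_1/f_jN_1)=\sum_{i\neq j}r_ir_j\,\ell(A/(f_i,f_j))$.

Put $V_i=N_i/xN_i$. The class of $N/xN$ is the image of the class of $N$ in $\Ext^1_A(N_2,V_1)=\Ext^1_{A/(x)}(V_2,V_1)$. This map is onto because $\Ext^2_A(N_2,-)=0$. Now use Lemma \ref{lem:HL} and induction.
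\end{proof}

\subsection{A sum over lattice points}
The point of the next result is that its coefficients do not depend on the rank. We write $|l|$ for the Euclidean norm.

\begin{proposition}\label{prop:latticesum}
Let $R$ be a branch of finite mass, and let $d=\ell(R/xR)$. There are numbers $\gamma_l$, with $|\gamma_l|\leq C^{1+|l|}$ for some $C$, such that for all $r$
$$G_r(R)=\sum_{l\in\Lambda_d}\gamma_l\,\ee_{r+l_1}\cdots\ee_{r+l_d}.$$
\end{proposition}

\begin{proof}
Only weakly decreasing vectors in $\Lambda_d$ will occur, and we order them by dominance. Each such $\kappa$ satisfies $\kappa\geq0$, and $\kappa\leq l$ implies $|\kappa|\leq|l|$. The \emph{height} of $l-\kappa$ is the sum of its coefficients in the basis of simple roots.

Let $P_{r,\kappa}=P_\lambda(Y;q)$, where $\lambda$ has column lengths $r+\kappa_i$, and let $P_{r,\kappa}=0$ if $r+\kappa_d<0$. Let $e_{r,\kappa}=\prod e_{r+\kappa_i}(Y)$. By the Pieri rule \cite[III (3.2)]{Macdonald}, the coefficient of $P_\lambda$ in $P_\nu e_{|\lambda|-|\nu|}$ is $\prod_i{\lambda'_i-\lambda'_{i+1}\brack\lambda'_i-\nu'_i}_q$. Iterating gives
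$$e_{r,\kappa}=\sum_{l\geq\kappa}\alpha(\kappa,l)P_{r,l},\qquad\alpha(\kappa,\kappa)=1.$$
Here $\alpha(\kappa,l)$ is a sum over the Gelfand--Tsetlin patterns with top row $r+l$ and weight $r+\kappa$. Each term is a product of at most $d^2$ Gaussian binomials that depend only on differences of entries. So $\alpha$ is independent of $r$.

A Gaussian binomial is at most $1/(q)_\infty$. If $l-\kappa$ has height $h\geq1$, there are at most $(1+h)^{d^2}$ patterns, so $\alpha(\kappa,l)\leq C_1^h$. There are at most $(2d)^h$ strictly increasing chains from $\kappa$ to $l$, and $h$ is at most the height of $l$. Inverting the triangular matrix $\alpha$ as a signed sum over chains, we get
$$P_{r,\kappa}=\sum_{l\geq\kappa}\beta(\kappa,l)e_{r,l},\qquad|\beta(\kappa,l)|\leq C_2^{|l|}.$$

Let $N_0\subset K^j$ have no free summand, let $\nu$ be the type of $N_0/xN_0$, and put $\kappa_i=\nu'_i-j$. By Lemma \ref{lem:free}, all parts of $\nu$ are less than $d$, so $\kappa_d=-j$. Modulo $x$, the lattice $R^{r-j}\oplus N_0$ has type $\lambda=(d^{r-j})\cup\nu$, and $b_\lambda=(q)_{r-j}b_\nu$. Its contribution to $G_r(R)$ is therefore
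$$\wt(N_0)\,b_\nu\,q^{-d\binom r2-|\kappa|^2/2}P_{r,\kappa}.$$
This expression correctly vanishes when $j>r$. Since $e_{r,l}=q^{d\binom r2+|l|^2/2}\prod\ee_{r+l_i}$, we may take
$$\gamma_l=\sum_{N_0:\ \kappa\leq l}\wt(N_0)\,b_\nu\,\beta(\kappa,l)\,q^{(|l|^2-|\kappa|^2)/2}.$$
Then $|\gamma_l|\leq\mass(R)\,C_2^{|l|}$.
\end{proof}

\section{Blowing Up}\label{sec:blowup}
In this section we show that one step of the resolution acts on $\Sym$ by a ring homomorphism.

Suppose that all branches of $E$ have slope $b/a$. The ring $B$ of Section \ref{sec:data} then acts on $E$ through $S$. For a $B$-stable lattice $N'$, the $k[z^{\pm1}]$-module $V'=N'/x'N'$ has a dimension $n$ independent of $N'$, and $\ell(N/xN)=an$ for every lattice $N$. Define $H_{V'}$ by counting $z$-stable flags according to their dimensions over $k$, and put $G'(E)=\int_{N'}H_{V'}$.

\subsection{Linearity}
\begin{proposition}\label{prop:linear}
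There is a linear map $\Phi:\Sym_n\to\Sym_{an}$, depending only on $k,a,b,n$, such that $G(E)=\Phi(G'(E))$ for all $(A,x,y,E)$ as above.
\end{proposition}

The proof moves a real parameter $\sigma$ from $0$ to $b/a$.

\subsubsection{Chains}
A \emph{$\sigma$-chain} is a decreasing, left continuous family of lattices $L_s$, $s\in\R$, with
$$xL_s=L_{s+1},\qquad yL_s\subset L_{s+\sigma}.$$
It suffices to check the second condition at the jumps. Let $\gr L=\bigoplus_{s\in\R/\Z}L_s/L_{s+}$, on which $y$ acts with degree $\sigma$. For $\sigma>0$ this is a graded $k[y]$-module. For $\sigma=0$ its pieces are modules over $A/(x)$, and by its isomorphism class we mean the list of their types.

The \emph{type} $\tau$ of $L$ is the multiset of $an$ points of $\R/\Z$ given by the jumps, counted by length. Let $W(\sigma,\tau)=\int_L1$, taken over the $\sigma$-chains of type $\tau$. Let $W(\sigma,V)$ be the same integral over the chains with $\gr L\cong V$.

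With $k,a,b,n$ fixed, we regard these as functions of $(A,x,y,E)$. Let $\mathcal S_\sigma$ be the span of the $W(\sigma,\tau)$, and $\mathcal T_\sigma$ the span of the $W(\sigma,V)$. The coefficients of $G(E)$ lie in $\mathcal T_0$.

\subsubsection{Nearby chains}
Given $(\sigma,\tau)$, let $J\subset\R$ be the set of jumps. Choose $\eta>0$ so that distinct points of $J\cup(J+\sigma)$ are more than $4\eta$ apart. Say $(\sigma',\tau')$ is \emph{near} $(\sigma,\tau)$ if it is obtained by moving $\sigma$ and each point of $\tau$ by less than $\eta$.

A $\sigma'$-chain $L'$ of type $\tau'$ then gives a $\sigma$-chain of type $\tau$, by setting $L_s=L'_{s-\eta}$ for $s\in J$. We recover $L'$ from $L$ and the filtration $F_u=\bigoplus_sL'_{s+u}/L_{s+}$ of $\gr L$, where $|u|\leq2\eta$. The filtrations that occur are exactly those by graded submodules that have the lengths prescribed by $\tau'$ and satisfy
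\begin{equation}\label{eq:filtration}
yF_u\subset F_{u+\sigma'-\sigma}.
\end{equation}
Here a submodule of $L_s/L_{s+}$ means an $A$-submodule, which for $\sigma>0$ is any subspace. The number of these filtrations depends only on the class of $\gr L$. For $\sigma=0$ this uses that Hall numbers depend only on $|k|$.

The space of types is compact. So if $\sigma'$ is close enough to $\sigma$, every $(\sigma',\tau')$ is near some $(\sigma,\tau)$, and
\begin{equation}\label{eq:near}
\mathcal S_{\sigma'}\subset\mathcal T_\sigma.
\end{equation}

\begin{lemma}\label{lem:up}
If $0\leq\sigma<b/a$, each element of $\mathcal T_\sigma$ lies in $\mathcal S_{\sigma+\epsilon}$ for all small $\epsilon>0$.
\end{lemma}

\begin{proof}
Since $z\in S$, for each chain there is a $c$ with $y^{ai}L_s\subset L_{s+bi-c}$ for all $i\geq0$. As $b>a\sigma$, the action of $y$ on $\gr L$ is nilpotent. A nilpotent class $V$ is determined by the graded lengths of the $y^iV$.

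Given $V$, form $\tau'$ by moving the points belonging to $y^iV/y^{i+1}V$ up by $i\epsilon$. By \eqref{eq:filtration},
$$W(\sigma+\epsilon,\tau')=\sum_Un_{VU}W(\sigma,U),$$
where $n_{VU}$ counts the filtrations $U=F^0\supset F^1\supset\cdots$ in which $yF^i\subset F^{i+1}$ and $F^i$ has the graded lengths of $y^iV$. Such a filtration has $y^iU\subset F^i$. So the finite matrix $(n_{VU})$ is unitriangular, and we can solve for $W(\sigma,V)$.
\end{proof}

\begin{lemma}\label{lem:end}
If $\sigma'$ is close enough to $b/a$, then $\mathcal S_{\sigma'}$ lies in the span of the coefficients of $G'(E)$.
\end{lemma}

\begin{proof}
Put $\sigma=b/a$, and let $(\sigma',\tau')$ be near $(\sigma,\tau)$. In a $\sigma$-chain $zL_s\subset L_s$, with equality because $z$ is a unit of $S$. This forces $yL_s=L_{s+\sigma}$, and so $x'L_s=L_{s+1/a}$. Thus every $L_s$ is $B$-stable, and we may assume that $\tau$ has period $1/a$.

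Let $s$ be midway between two consecutive jumps of $\tau$. A $\sigma'$-chain $L'$ of type $\tau'$ gives a $B$-stable lattice $N'=L'_s$, and flags in $V'=N'/x'N'$ defined by
$$F^i_u=y^{-i}L'_{s+i\sigma+u}\big/x'N',\qquad0\leq u\leq1/a,\quad0\leq i\leq a.$$
Since $a$ and $b$ are relatively prime, these determine $L'$. The flags that occur are exactly those with the dimensions prescribed by $\tau'$ that satisfy $F^a=z^{-1}F^0$ and, at the jumps, $F^i_u\subset F^{i+1}_{u+\sigma'-\sigma}$.

The number of such tuples is $\sum_FT(F,z^{-1}F)$, where $T$ is a $\GL_n(k)$-invariant kernel on a partial flag variety that depends only on $\sigma'$ and $\tau'$. As a function of $z\in\GL_n(k)$, this trace is a linear combination of the irreducible characters occurring in functions on complete flags. By Steinberg \cite{Steinberg}, these are linear combinations of the permutation characters on partial flags. The values of the latter at $z$ are the coefficients of $H_{V'}$.
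\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:linear}]
Fix a coefficient of $G(E)$, and consider the $\sigma\in(0,b/a)$ for which it lies in $\mathcal S_\sigma$. This set is nonempty by Lemma \ref{lem:up}. Let $\sigma_0$ be its supremum. By \eqref{eq:near} the coefficient lies in $\mathcal T_{\sigma_0}$, so Lemma \ref{lem:up} forces $\sigma_0=b/a$. Lemma \ref{lem:end} finishes the proof.
\end{proof}

\subsection{Multiplicativity}
Define $\varphi_{a,b}=q^{abn^2/2}\Phi$ on $\Sym_n$. Let $\psi_e:\Sym\to\Sym$ be the substitution $X_i\mapsto X_i^e$.

\begin{proposition}\label{prop:blowup}
The map $\varphi_{a,b}$ is a ring homomorphism. If $R$ is a branch with first triple $(a,b,e)$ and strict transform $R'$, and $n=\dim_kR'/x'R'$, then
$$G_r(R)=q^{-(a+b-1)nr^2/2}\,\varphi_{a,b}\psi_e\,G_r(R').$$
\end{proposition}

\begin{proof}
Let $c_1,c_2,\dots$ be the smaller entries of the successive pairs in the subtractive Euclidean algorithm from $(a,b)$ to $(1,1)$. Then $\sum c_i=a+b-1$ and $\sum c_i^2=ab$. The multiplicities of $R$ at the points blown up are the $nc_i$. By Noether's formulas,
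$$\dim_kR'/R=\sum\binom{nc_i}2=\frac{abn^2-(a+b-1)n}2,$$
and the intersection number of two branches drops by $ab\,n_1n_2$. Also $G'(K^r)=|S/R'|^{r^2}\psi_eG_r(R')$, since dimensions over $k$ are $e$ times lengths over $A'$. The formula now follows from Proposition \ref{prop:linear}.

For the first claim, take $A=k[[x,y]]$ and the branches $y^a=x^b(1+x^i)$, $i\geq1$. Their strict transforms are regular with uniformizer $x'$, and all pass through $z=1$. Apply Lemma \ref{lem:descent} to $\bigoplus K_i^{r_i}$ over both $A$ and $A'$. This gives
$$\Phi\Big(\prod\ee_{r_i}\Big)=q^{-ab\sum_{i<j}r_ir_j}\prod\Phi(\ee_{r_i}),$$
which says that $\varphi_{a,b}$ is multiplicative.
\end{proof}

\section{Dyck Paths and the Curve \texorpdfstring{$y^a=x^b$}{y\^{}a=x\^{}b}}\label{sec:torus}
In this section we compute $\varepsilon\varphi_{a,b}$. Put $m=a+b$.

\subsection{Averaging over curves}
Let $\mathcal D_n$ be the set of north-east lattice paths from $(0,0)$ to $(an,bn)$ that stay weakly above the diagonal. Let $\mathbf{area}$ be the Euclidean area between such a path and the diagonal. Formulas like the next one appear in \cite{KT,GMO}. We prove it by looking at a random matrix.

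\begin{lemma}\label{lem:dyck}
We have $\varepsilon\varphi_{a,b}(h_n)=\sum_{\pi\in\mathcal D_n}q^{\mathbf{area}(\pi)}$.
\end{lemma}

\begin{proof}
Let $O=k[[x]]$ and $F=k((x))$, and give $\Mat_N(O)$ volume $1$. Let $P$ be a convex polygonal path from $(0,0)$ to $(N,M)$, with lattice vertices and nonnegative slopes. Define $v(P)$ to be $1/(q)_N$ times the volume of the set of matrices in $\Mat_N(O)$ whose eigenvalues have the slopes of $P$ as their valuations.

\emph{Step 1.} Suppose that a vertex cuts $P$ into $P_1$ followed by $P_2$. A matrix with polygon $P$ has a unique invariant subspace with polygon $P_1$. The map from pairs (subspace, matrix preserving it) to matrices has as its Jacobian the resultant of the two diagonal blocks, which has valuation $M_1N_2$. The Grassmannian has volume $(q)_N/((q)_{N_1}(q)_{N_2})$. Hence
$$v(P)=q^{M_1N_2}v(P_1)v(P_2).$$
Sorting matrices by their image gives
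\begin{equation}\label{eq:det}
\frac1{(q)_N}\int_{\Mat_N(O)}w^{\ord\det}=\frac1{(wq;q)_N}.
\end{equation}
So the sum of $v(P)$ over all $P$ ending at $(N,M)$ is the sum of $q^{\sum s_i}$ over the integer sequences $0\leq s_1\leq\dots\leq s_N=M$.

Let $v^*(P)$ be the part of the latter sum in which $P$ is the lower convex hull of the origin and the points $(i,s_i)$. Then $v^*$ factors at a vertex in the same way as $v$. By induction on $N$ the two agree when $P$ has a vertex other than its ends. As their totals agree, they also agree on the one remaining $P$, the segment. For the segment to $(an,bn)$ this reads
$$v=q^{abn^2/2}\sum_{\pi\in\mathcal D_n}q^{\mathbf{area}(\pi)}.$$

\emph{Step 2.} Let $\Omega\subset\Mat_{an}(F)$ be the set of matrices whose eigenvalues all have valuation $b/a$. Almost every $y\in\Omega$ has separable characteristic polynomial, and makes $F^{an}$ into a module $E$ as in Proposition \ref{prop:linear}. Then $\varepsilon G(E)$ is the orbital integral at $y$ of the function equal to $1/(q)_{an}$ on $\Omega\cap\Mat_{an}(O)$ and to $0$ elsewhere. The total integral of this function is $v$.

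Fix a decreasing chain of $O$-lattices $L_i$, $i\in\Z$, with $\dim L_i/L_{i+1}=n$ and $xL_i=L_{i+a}$. The group $\GL_{an}(F)$ acts transitively on such chains; let $U$ be the stabilizer of ours. The $B$-stable lattices $N'$ correspond, by $N'\mapsto(x'^iN')$, to the chains that $y$ shifts by $b$ steps. So $\varepsilon\Phi G'(E)$ is the orbital integral of the function equal to $\varepsilon\Phi(H_{L_0/L_1})/\vol(U)$ on the set $\{y\mid yL_i=L_{i+b}\text{ for all }i\}$, and to $0$ elsewhere.

This set is a coset $y_0U$ with $\ord\det y_0=bn$, so it has volume $q^{abn^2}\vol(U)$. On it, the action of $z=y^a/x^b$ on $L_0/L_1$ is a product of $a$ independent uniform isomorphisms, and so is uniform in $\GL_n(k)$. By Burnside's lemma the average of $H_{L_0/L_1}$ is $h_n$. The total integral of the second function is therefore $q^{abn^2}\varepsilon\Phi(h_n)$.

By Proposition \ref{prop:linear} the two functions have the same orbital integrals almost everywhere. By Weyl's integration formula they have the same total integral. Thus $v=q^{abn^2/2}\varepsilon\varphi_{a,b}(h_n)$.
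\end{proof}

\subsection{Cylindric partitions}
Give the lattice point $(i,j)$ the \emph{level} $aj-bi$. Levels identify the lattice points of the cylinder $\R^2/\Z(a,b)$ with $\Z$. A north step adds $a$ and an east step subtracts $b$. Among the closed north-east paths of length $m$ with nonnegative levels there is a lowest one, $\pi_0$. Its $i$th step starts at level $ai\bmod m$, and goes north exactly when this level is less than $b$.

A \emph{cylindric partition} is a filling of the cells above $\pi_0$ by nonnegative integers, almost all zero, that weakly decrease to the north and to the west. Let $\CP_r$ be the sum of $q^{\text{size}}$ over those with entries at most $r$.

\begin{theorem}\label{thm:torus}
We have $\mu_r(R_{a,b})=\CP_r$ and $\mass(R_{a,b})=\RR_{a,b}(q)/(q)_\infty$.
\end{theorem}

\begin{proof}
Consider the directed graph on $\N$ with edges $s\to s+a$ and $s\to s-b$, where an edge leaving $s$ has weight $(uq^s)^{1/m}$. The paths in $\mathcal D_n$ are its closed walks at $0$ of length $mn$. The map $(i,j)\mapsto(i+j,aj-bi)$ has determinant $m$, so the walk $\pi$ has weight $u^nq^{\mathbf{area}(\pi)}$.

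A simple cycle in the graph is a simple closed curve around the cylinder, so it has length $m$. Let $D_ru^r$ be the total weight of the sets of $r$ disjoint cycles, and put $D(u)=\sum(-u)^rD_r$. Then $D(u)=\det(1-T)$ for the weighted adjacency matrix $T$. Deleting the vertex $0$ has the effect of raising all levels by one, which gives $D(qu)$. Cramer's rule, applied to finite truncations of the graph, and Lemma \ref{lem:dyck} give
$$\sum_n\varepsilon\varphi_{a,b}(h_n)u^n=\frac{D(qu)}{D(u)}.$$
By the definition of $Y$, the series $\sum h_nu^n$ is obtained in the same way from $\sum(-u)^re_r(Y)$. Such a relation determines a series with constant term $1$, so $\varepsilon\varphi_{a,b}(e_r(Y))=D_r$.

Order $r$ disjoint cycles from the bottom, and translate the $i$th by $(i-1)(1,-1)$. The result is an arbitrary sequence of $r$ weakly nested paths weakly above $\pi_0$. These are the level lines of a cylindric partition with entries at most $r$, and each unit of size contributes a factor $q$. The lowest configuration occupies the levels $0,\dots,mr-1$. Hence $D_r=q^{r(mr-1)/2}\CP_r$, and by Proposition \ref{prop:blowup}
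$$\mu_r(R_{a,b})=q^{-(m-1)r^2/2}\varepsilon\varphi_{a,b}(\ee_r)=\CP_r.$$

Borodin's formula \cite[Proposition 5.1]{Borodin} states that $\CP_\infty=\prod_{i\geq1}(1-q^i)^{-\kappa_i}$. Here $\kappa_i=1$ if $m\mid i$. Otherwise $\kappa_i$ is the number of $j\in\Z/m$ such that step $j$ of $\pi_0$ goes north and step $j+i$ goes east. This is the number of points that leave an interval of length $b$ in $\Z/m$ when shifted by $ai$, namely $\min(a,b,\|ai\|)$.
\end{proof}

When $r=1$, the cells with entry $0$ form an arbitrary nonempty subset of $\N$ closed under adding $a$ and $b$. This gives the formula for $\mu_1(R_{a,b})$ in the introduction.

\section{The Mass of a Branch}\label{sec:branch}
We now prove the asymptotic form of the False Hope. Fix $q_0$. In this section $q$ may be any positive integer power of $q_0$.

\subsection{Regular sequences}
\begin{definition}
A sequence $c_r$, $r\geq0$, is \emph{regular} if there are $\alpha_0,\alpha_1,\dots$ such that, for every $J$,
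\begin{equation}\label{eq:regular}
c_r=\sum_{j<J}\alpha_jq_0^{jr}+O(q_0^{Jr}).
\end{equation}
A ring homomorphism $\rho:\Sym\to\C$ has \emph{order $m$ and constant $\chi$} with respect to $q$ if $\rho(\ee_r)=q^{(m-1)r^2/2}c_r$, where $c_r$ is regular with limit $\chi/(q)_\infty$.
\end{definition}

For example, $1/(q)_r=(q^{r+1};q)_\infty/(q)_\infty$ is regular, so $\varepsilon$ has order $1$ and constant $1$. We set $c_r=0$ for $r<0$.

\begin{lemma}\label{lem:regular}
Let $c_r$ be regular with limit $c$, and suppose that $|\theta_l|\leq C^{1+|l|}q^{|l|^2/2}$. Then $\sum_{l\in\Lambda_d}\theta_l\prod_ic_{r+l_i}$ is regular, with limit $c^d\sum\theta_l$.
\end{lemma}

\begin{proof}
The estimate \eqref{eq:regular} holds uniformly for all $r\in\Z$, since for negative $r$ the error term dominates the others. So $\prod c_{r+l_i}$ has an expansion of the same form. For fixed $J$, its coefficients and implied constant grow at most exponentially in $|l|$. We may therefore sum against $\theta_l$.
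\end{proof}

\subsection{One step of the resolution}
\begin{proposition}\label{prop:step}
Suppose that $\rho$ has order $m$ and constant $\chi$, where either $m\geq2$ is an integer, or $\rho=\varepsilon$ and $m=\chi=1$. Put $m'=am+b$. Then $\rho\varphi_{a,b}$ has order $m'$ and constant $\chi^a\,\RR_{a,m'-a}(q)$.
\end{proposition}

\begin{proof}
First let $m\geq2$. Proposition \ref{prop:blowup} gives $\varphi_{a,b}(\ee_r)=q^{(a+b-1)r^2/2}G_r(R_{a,b})$. The ring $R_{a,b}$ has finite mass by Theorem \ref{thm:torus}, so Proposition \ref{prop:latticesum} applies to it, with $d=a$. We get $\rho\varphi_{a,b}(\ee_r)=q^{(m'-1)r^2/2}c'_r$, where
\begin{equation}\label{eq:compare}
c'_r=q^{-(m-1)ar^2/2}\rho\,G_r(R_{a,b})=\sum_{l\in\Lambda_a}\gamma_l\,q^{(m-1)|l|^2/2}\prod_ic_{r+l_i}.
\end{equation}
By Lemma \ref{lem:regular}, $c'_r$ is regular with limit $\chi^a\Gamma$, where $\Gamma$ depends only on $a,b,m,q$.

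To find $\Gamma$ we may use any homomorphism of order $m$. Take $\rho^0=\varepsilon\varphi_{1,m-1}$. Its sequence is $\mu_r(R_{1,m-1})=1/(q)_r$, so it has order $m$ and constant $1$. The branch
$$(y-x^{m-1})^a=x^{m'-a}$$
is isomorphic to $R_{a,m'-a}$. It has slope $m-1$, and its strict transform is $(z-1)^a=x^b$. So by Proposition \ref{prop:blowup}, the sequence \eqref{eq:compare} for $\rho^0$ is $\mu_r(R_{a,m'-a})$. Theorem \ref{thm:torus} now gives $\Gamma=\RR_{a,m'-a}(q)/(q)_\infty$.

If $\rho=\varepsilon$, then $c'_r=\mu_r(R_{a,b})$, and by Theorem \ref{thm:torus} only regularity remains to be shown. The previous paragraph, with $m=2$, shows that $\mu_r(R_{a,a+b})$ is regular for all relatively prime $a,b$. Since $R_{a,b}\cong R_{b,a}$, this covers every case except $R_{1,1}$, where $\mu_r=1/(q)_r$.
\end{proof}

\begin{proposition}\label{prop:residue}
If $\rho$ has order $m\geq1$ and constant $\chi$ with respect to $q$, then $\rho\psi_e$ has order $m$ and constant $\chi^e\,\Theta_e(q^m)/\Theta_e(q)$ with respect to $q^e$.
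\end{proposition}

\begin{proof}
Let $\zeta$ be a primitive $e$th root of unity. Comparing coefficients in $\prod_i(1-u^eY_i^e)=\prod_{j=1}^e\prod_i(1-\zeta^juY_i)$ gives
\begin{equation}\label{eq:graeffe}
e_r(Y_1^e,Y_2^e,\dots)=\sum_{l\in\Lambda_e}\zeta^{\sum jl_j}\prod_je_{r+l_j}(Y).
\end{equation}
Let $\ee'_r$ be $\ee_r$ formed with $q^e$ in place of $q$. Checking on power sums, $\psi_e(\ee'_r)$ is $q^{-e\binom r2}$ times the left side. Hence
$$\rho\psi_e(\ee'_r)=q^{e(m-1)r^2/2}\sum_{l\in\Lambda_e}\zeta^{\sum jl_j}q^{m|l|^2/2}\prod_jc_{r+l_j}.$$
By Lemma \ref{lem:regular}, it remains to show that $\sum_l\zeta^{\sum jl_j}P^{|l|^2/2}=\Theta_e(P)$ for $P=q^m$. To see this, put $Y=(1,P,P^2,\dots)$ in \eqref{eq:graeffe}, so that $e_r(Y)=P^{\binom r2}/(P)_r$. Divide by $P^{e\binom r2}$ and let $r\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(3)}
Put $\rho_0=\varepsilon$ and $\rho_j=\rho_{j-1}\varphi_{a_j,b_j}\psi_{e_j}$, where $\varphi_{a_j,b_j}$ is formed with $q_{j-1}$. By Propositions \ref{prop:step} and \ref{prop:residue}, $\rho_j$ has order $m_j$ with respect to $q_j$. Its constant satisfies $\chi_0=1$ and
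$$\chi_j=\chi_{j-1}^{a_je_j}\,\RR_{a_j,m_j-a_j}(q_{j-1})^{e_j}\,\frac{\Theta_{e_j}(q_{j-1}^{m_j})}{\Theta_{e_j}(q_{j-1})}.$$
So $\chi_g$ is the product over $j$ in the theorem.

Now apply Proposition \ref{prop:blowup} $g$ times. The last strict transform has $G_r=\ee_r$. At step $j$ we have $n=e_jd_j$, and $q_{j-1}^n=q_g^{a_{j+1}\cdots a_g}$. The recursion for $m_j$ gives
$$\sum_j(a_j+b_j-1)\,a_{j+1}\cdots a_g=m_g-1.$$
Therefore
$$\mu_r(R)=q_g^{-(m_g-1)r^2/2}\rho_g(\ee_r).$$
This sequence is regular, with limit $\chi_g/(q_g)_\infty$.\qed

\section{The \texorpdfstring{$t$}{t}-analog}
We finish by deducing Theorem \ref{thm:entire} from the regularity of $\mu_r(R)$.

\subsection{Modules with many generators are rare}
\begin{lemma}\label{lem:W}
If $R$ is planar, then $W(u)=\sum w_su^s$ is entire.
\end{lemma}

\begin{proof}
Products of regular sequences are regular. So by Section \ref{sec:branch} and Proposition \ref{prop:volume}, the sequence $\mu_r(R)/(q)_r$ is regular. Its generating function is therefore meromorphic on $\C$, with at most simple poles at $1,q^{-1},q^{-2},\dots$. By \eqref{eq:ws}, this generating function is $W(u)/(u;q)_\infty$.
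\end{proof}

\subsection{Proof of Theorem \ref{thm:entire}}
The series $Z_S(t)$ converges for $|t|<1/q$. If $Z_R/Z_S$ is entire, then $Z_R(1)$ is finite, and $R$ is planar by Theorem \ref{thm:main}(1).

Conversely, let $R$ be planar. The series
$$Z_r(t)=\sum_{N\subset R^r}|R^r/N|^{-r}t^{\ell(R^r/N)}$$
tend to $Z_R(t)$ coefficientwise. By Cauchy's estimates, it suffices to show that the $Z_r/Z_S$ are entire, and bounded on each disc $|t|\leq T$ uniformly in $r$. Take $T\geq1$. By Proposition \ref{prop:volume}, $Z_r(t)$ is the sum over classes $N$ of $\wt(N)$ times the average of $t^{\ell(R^r/hN)}$ over $h\in\Hom(N,R^r)$.

Choose an ideal $\cc$ of finite index in $S$ with $\cc\subset\m$. We average over one coset of the subgroup
$$\Hom_S(SN,\cc R^r)\cong\prod_i\Mat_r(S_i)$$
at a time. The number $s$ of generators of $R^r/hN$ is constant on the coset. By the Smith normal form, in suitable bases the coset contains an element $h_0$ whose $i$th component is $\mathrm{diag}(D_i,1_{l_i})$, with $D_i$ diagonal and all its diagonal entries of negative valuation.

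Since $h_0^{-1}$ is integral, $h_0SN\supset\cc R^r$. Hence $h_0N\supset\cc^2R^r$, and
$$\ell_0=\ell(R^r/h_0N)\leq s\,\ell(R/\cc^2).$$
For random $h$ in the coset, the determinant of the upper left block of the $i$th component has the same valuation as $\det D_i$. Its Schur complement is uniform in $\Mat_{l_i}(S_i)$. By \eqref{eq:det}, which holds over any complete discrete valuation ring, the average over the coset divided by $Z_S(t)$ is
$$t^{\ell_0}\prod_i(q^{n_i})_{l_i}\,\big(t^{n_i}q^{n_i(l_i+1)};q^{n_i}\big)_\infty.$$
This is entire. On $|t|\leq T$ it is at most $C_T\,T^{s\ell(R/\cc^2)}$, where $C_T$ depends only on $R$ and $T$. Sum over the finitely many classes and cosets, and use Proposition \ref{prop:volume} again. The submodules whose quotient has $s$ generators have total weight at most $w_s$, so
$$|Z_r(t)/Z_S(t)|\leq C_T\,W\big(T^{\ell(R/\cc^2)}\big).$$
The right side is finite by Lemma \ref{lem:W}.\qed

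\subsection{Proof of Corollary \ref{cor:matrices}}
Decomposing modules by their support shows that $\sum_n|C(\Mat_n)|\,t^n/|\GL_n(k)|$ is the product of the local series $Z_{R_P}(t^{\deg P})$ over the closed points of $C$. For $\widetilde C$ this product is $\prod_{i\geq1}\zeta_{\widetilde C}(q^it)$, where $\zeta_{\widetilde C}$ is the Hasse--Weil zeta function. It has a simple pole at $t=1$, at most a simple pole at $t=1/q$, and no other poles with $|t|<q^{-2}$.

By Theorem \ref{thm:entire}, the series for $C$ is obtained from it by multiplying by an entire function. The value of this function at $1$ is the product in the corollary. Comparing residues at $t=1$ gives the result.\qed

\end{document}
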